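\documentclass[11pt]{amsart}
\usepackage{lmodern,fullpage,parskip,amssymb,hyperref}

\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}

\newcommand{\bA}{\mathbb{A}}
\newcommand{\bC}{\mathbb{C}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\Ql}{\overline{\mathbb{Q}}_\ell}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\sA}{\mathsf{A}}
\newcommand{\sD}{\mathsf{D}}
\newcommand{\sE}{\mathsf{E}}
\newcommand{\fA}{\mathfrak{A}}
\newcommand{\an}{\mathrm{an}}
\newcommand{\pr}{\mathrm{pr}}
\newcommand{\FT}{\mathrm{FT}}
\newcommand{\Hom}{\mathrm{Hom}}
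\newcommand{\eps}{\epsilon}

\begin{document}
\title{Stokes data for wildly ramified local systems\\ and the Deligne--Simpson problem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove a wild version of Grothendieck's specialisation theorem. Let $G$ be a reductive group and $p$ a prime not dividing the order of its Weyl group. On any curve in characteristic $p$, the $\ell$-adic $G$-local systems with given, arbitrarily wild, local monodromy inject into the complex $G$-connections with the corresponding formal types. Thus, non-existence and uniqueness results for the irregular Deligne--Simpson problem carry over to characteristic $p$. The main step is a fully faithful tensor functor from meromorphically ramified \'etale local systems on a $p$-adic curve to irregular connections. Its construction rests on the completeness of $p$-adic isomonodromic deformations.
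\end{abstract}

\maketitle

\section{Introduction}

Let $G$ be a connected reductive group with Weyl group $W$. One can ask for $G$-local systems with prescribed local behaviour in two settings: connections on a complex curve, and $\ell$-adic sheaves on a curve in characteristic $p\neq\ell$. For tame singularities, these two Deligne--Simpson problems are linked by Grothendieck's specialisation theorem \cite[XIII]{SGA1}, which lifts every tame sheaf to a topological local system. Beyond the tame case, there is a long-standing analogy between irregularity and wild ramification \cite{DMR, Katz}, but the two sides are unequally understood. An irregular connection is determined by topological data, namely its Stokes data. This is how Kamgarpour and Whitbread \cite{KW}, following Jakob and Yun \cite{JY}, finished the isoclinic Deligne--Simpson problem and found new rigid connections. Both papers raise the question of $\ell$-adic counterparts, where such a description has been missing.

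In this paper, we attach Stokes data to wildly ramified sheaves. Let $K=\bC_p$, with residue field $k=\overline{\mathbb F}_p$, and fix an isomorphism $K\simeq\bC$. Let $X$ be a smooth projective curve over $\cO_K$, let $D$ be a union of disjoint sections, and put $U=X-D$. Every smooth connected curve over $k$ is of the form $U_k$. In \S\ref{ss:types}, we explain when a formal $G$-connection $\tau$ has \emph{good reduction}; its reduction $\bar\tau$ is a homomorphism from the inertia group to $G(\Ql)$. In the simplest case, reduction replaces an exponential $e^q$ by the Artin--Schreier sheaf of $q \bmod p$. We prove the following.

\begin{thm}\label{t:main}
Let $(\tau_x)_{x\in D}$ be formal $G$-connections with good reduction. There is an injection of sets of isomorphism classes
\[
\left\{\begin{array}{c}\ell\text{-adic $G$-local systems on $U_k$}\\ \text{with local monodromies $\bar\tau_x$}\end{array}\right\}
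\hookrightarrow
\left\{\begin{array}{c}\text{$G$-connections on $U_\bC$}\\ \text{with formal types $\tau_x$}\end{array}\right\},\qquad \rho\mapsto\nabla_\rho,
\]
such that the differential Galois group of $\nabla_\rho$ contains a conjugate of the monodromy group of $\rho$. If $p\nmid|W|$, then the local monodromies of every $\ell$-adic $G$-local system on $U_k$ are of the form $\bar\tau_x$.
\end{thm}

There is no restriction on the genus, the number of singularities, or the slopes, and $\rho$ need not be rigid or arithmetic. For the Deligne--Simpson problem, we obtain:

\begin{cor}\label{c:DS}
\begin{enumerate}
\item If there is an (irreducible) $G$-local system on $U_k$ with local monodromies $\bar\tau_x$, then there is an (irreducible) $G$-connection with formal types $\tau_x$. If the connection is unique, then so is the local system.
\item Let $G$ be simple and let $\rho$ be an isoclinic $G$-local system on $\mathbb G_{m,k}$ of slope $\nu$ and unipotent monodromy $\cC$ (see \S\ref{ss:isoclinic}). Then $\cC\geq\cC_\nu$, where $\cC_\nu$ is the class determined in \cite{JY,KW}. If $(\nu,\cC)$ is one of the rigid elliptic pairs of exceptional type listed in \cite{KW}, then $\rho$ is physically rigid.
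\end{enumerate}
\end{cor}

As in the tame case, Theorem \ref{t:main} is proved by lifting to characteristic zero and applying a Riemann existence theorem. The lift is no longer algebraic. It is an \'etale local system on the $p$-adic analytic curve $U_K^{\an}$, with exponential singularities of the kind introduced by Ramero \cite{Ramero}. We call such local systems \emph{meromorphic}; see \S\ref{ss:basic}. Most of the paper is devoted to the next result, which holds for every $p$ and every smooth curve $U$ over $K$.

\begin{thm}\label{t:RH}
Fix a bound on the slopes and a common denominator for them. There is an exact, fully faithful tensor functor from meromorphic $\ell$-adic local systems on $U^{\an}_K$ to algebraic connections on $U_\bC$. Its image is closed under subobjects, and it preserves formal types, compatibly with tensor products.
\end{thm}

When $U=\Gm$, one end is tame, and the exponents at the other end are monomials of the same degree, the functor is a composite of two Fourier transforms. To reach this case, we multiply all exponents by a parameter $\lambda$ and deform the local system isomonodromically until $\lambda\to0$. The curve then breaks into pieces carrying one monomial each. Over $\bC$, such a deformation exists because one can keep the Stokes data constant. Here, its existence is the main difficulty.

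We first unfold each singularity into a cluster of tame ones of order $p^e$, with $e$ large. The unfolded local system deforms without obstruction, and we must show that it can be folded back everywhere along the deformation. To this end, we attach to it a spectral curve, whose tautological form is locally close to a logarithmic differential. We prove that such curves are rigid, because a curve in characteristic zero has only finitely many cyclic covers of given degree and branch locus. This can be viewed as a $p$-adic counterpart of the conservation of periods in the asymptotics of Painlev\'e equations.

Let us describe the relation to earlier work. Katz \cite{Katz} compared connections and sheaves that are Fourier transforms of a common object. An \emph{arithmetic} local system has a crystalline companion \cite{Abe}, which is another route to a connection. Xu and Yi \cite{XY} recently used companions to prove physical rigidity for the $\ell$-adic counterparts of $\theta$-connections and Airy connections. The $p$-adic exponential sheaf and its Fourier transform are due to Ramero \cite{Ramero}, and Lemmas \ref{l:vanish}, \ref{l:lisse} and \ref{l:split} are variants of results in \cite{Ramero, Ramero2, Kedlaya}. Our unfolding is modelled on the deformation from Artin--Schreier to Kummer covers \cite{SOS} and on confluence \cite{LR}. The spectral curve is a form of Kato's refined Swan conductor \cite{Kato}, and is suggested by the $p$-adic Simpson correspondence \cite{Faltings}.

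The maps in both theorems depend on choices. We do not determine their images; in particular, we do not address the existence of $\ell$-adic analogues of a given connection.

\subsection{Structure of the text}
In \S\ref{s:mero}, we define meromorphic local systems and prove two cohomological lemmas. In \S\ref{s:spectral}, we construct spectral curves and prove their rigidity. This is applied to isomonodromic deformations in \S\ref{s:iso}. We prove Theorem \ref{t:RH} in \S\ref{s:RH}, and Theorem \ref{t:main} and its corollary in \S\ref{s:charp}.

\section{Meromorphic local systems}\label{s:mero}

We normalise $|p|=1/p$ and fix $\pi\in K$ with $\pi^{p-1}=-p$. We use Berkovich spaces and their \'etale cohomology \cite{Berkovich}; operations on sheaves are derived. Let $\breve{\mathbb Q}_\ell$ be the completed maximal unramified extension of $\mathbb Q_\ell$ and $\sE\supset\Ql$ an algebraic closure of it. We fix an isomorphism $\sE\simeq\bC$. Let $\cO$ be the ring of integers in a finite extension of $\breve{\mathbb Q}_\ell$, and let $\Lambda$ be an Artinian quotient of $\cO$. Then $\Lambda$ contains $\mu_{p^\infty}$ and is a union of finite rings.

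\subsection{Basic definitions}\label{ss:basic}
A \emph{local system} is a locally constant sheaf of finite free $\Lambda$-modules, and a \emph{subobject} is required to have free quotient. We call a local system \emph{finite} if it is defined over a finite subring of $\Lambda$. This is automatic on a compact space. An algebraic local system on $\Gm$, or its restriction to an annulus or punctured disc, is called \emph{Kummer}. We shall use two standard facts.
\begin{enumerate}
\item[(A)] Local systems on a compact analytic domain, and their morphisms, extend to a neighbourhood. Likewise, they extend from a compact geometric fibre of a family to an \'etale neighbourhood in the base \cite[\S\S4.3, 5.3]{Berkovich}.
\item[(B)] A finite local system on a smooth algebraic curve over $K$ is algebraic. A finite local system on the complement of a normal crossing divisor becomes unramified, locally along the divisor, after extracting roots of its equations; see \cite{Lut} and \cite[\S4.2]{DLLZ}.
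\end{enumerate}

The equation $\log x=\pi w$, with $|x-1|<1$, defines a $\mu_{p^\infty}$-torsor on the $w$-line, hence a rank one local system $\cL$. Let $\cL(q)$ denote its pull-back along a function $q$. We have $\cL(q+q')=\cL(q)\otimes\cL(q')$. Given $e$, we write $\cK(f)$ for the rank one local system defined by $f^{1/p^e}$. Then
\begin{equation}\label{eq:LK}
\cL(q)=\cK(\exp(p^e\pi q))\qquad\text{wherever } |p^eq|<1.
\end{equation}

Let $U=X-D$ be a smooth curve over $K$. Fix positive integers $m$ and $r$. At each $x\in D$, choose a local coordinate $t$, put $u=t^{1/m}$, and let $Q$ be the $K$-span of $u^{-1},\dots,u^{-r}$. A local system $\cF$ on $U^\an$ is \emph{meromorphic} if, on a small punctured $u$-disc at each $x$,
\begin{equation}\label{eq:type}
\cF=\bigoplus_{q\in Q}\cL(q)\otimes N_q,\qquad N_q\text{ Kummer}.
\end{equation}
For $q\neq0$, the sheaf $\cL(q)\otimes N_q$ has no non-zero subquotient with finite monodromy on a punctured disc. Thus, \eqref{eq:type} is canonical and is respected by morphisms and subobjects. The $\mu_m$-equivariant graded object $(N_q)$ is the \emph{formal type} of $\cF$ at $x$. The same data define a formal connection, obtained by descending $\bigoplus\cE^q\otimes N_q$. Here $\cE^q$ is the exponential connection and $N_q$ is viewed as a regular connection.

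An \emph{$\ell$-adic} meromorphic local system is a compatible system of meromorphic local systems over the rings $\cO/\ell^i$, considered up to isogeny and enlargement of $\cO$. These form an $\sE$-linear Tannakian category. Until \S\ref{s:RH}, we work over $\Lambda$.

\subsection{Two cohomological lemmas}
Let $Y$ be a smooth curve without boundary, $Z$ an analytic space, and $f:Y\times Z\to Z$ the projection.

\begin{lem}\label{l:vanish}
Suppose the additive group $H=\{|h|\le\varrho\}$ acts on $Y$, with action map $a$. Let $M$ be a sheaf on $Y\times Z$ with $a^*M\simeq\cL(ch)\otimes\pr^*M$, where $c$ is a function on $Z$ and $|c|\varrho\geq1$. Then $f_*M=f_!M=0$.
\end{lem}

\begin{proof}
For each value of $c$, the sheaf $\cL(ch)$ is a non-trivial character of a $p$-power Galois cover of $H$ by a closed disc $\{|x-1|\le\varrho'\}$. Closed discs are acyclic, so $R\Gamma(H,\cL(ch))=0$. By proper base change, $\pr_*a^*M=0$, whereas $a_*a^*M=M$. Now use $fa=f\pr$ and the compactness of $H$.
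\end{proof}

The usual arguments now show that the Fourier transform $\FT(M)=\pr_{2!}(\pr_1^*M\otimes\cL(sw))$ is an autoequivalence of the derived category of $Z\times\bA^1$. It commutes with pull-back in $Z$ and takes $!$-convolution to tensor product \cite{Ramero}.

\begin{lem}\label{l:lisse}
Let $M$ be a local system on $Y\times Z$ and $Y_0\subset Y$ a compact domain. Suppose that, for every bounded complex $N$ on $Z$, the complex $f_*(M\otimes f^*N)$ is unchanged by restriction to $Y_0\times Z$. Then $f_!M^\vee$ and $f_*M$ are locally constant perfect complexes, whose formation commutes with base change.
\end{lem}

\begin{proof}
We argue as in \cite{LZ}. Put $M'=f_!M^\vee(1)[2]$. Poincar\'e duality and the projection formula for $Y_0$ give $\mathcal{H}om(M',N)=f_*(M\otimes f^*N)=f_*M\otimes N$. Thus, $M'$ is dualisable with dual $f_*M$. A dualisable complex is locally constant and perfect.
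\end{proof}

The hypothesis can be checked separately at each end of $Y$, on each direct summand there, and after a finite Galois cover. It holds at an end to which Lemma \ref{l:vanish} applies. For compact $Z$, it also holds at a puncture near which $M$ is finite: by (B), this reduces to the fact that a punctured disc and a circle have the same cohomology. Finally, it holds at a puncture near which $M=\cL(cq)\otimes M'$, where $M'$ is finite, $q\neq0$, and $c$ is invertible on the compact space $Z$. Indeed, in a coordinate $w$ with $q=w^{-d}$, the rule $q\mapsto q+h$ defines an action of any given $H$ on a small punctured disc, and $M'$ is equivariant if the disc is small enough.

\section{Spectral curves}\label{s:spectral}

In this section, the rank $n$ is fixed and $e\to\infty$. We write $C$ and $c$ for positive constants, and $o(1)$ for quantities tending to zero, uniformly in the local systems considered. A local system has \emph{level} $e$ if it is defined over a finite subring of $\Lambda$ whose group of $p$-power roots of unity is $\mu_{p^e}$. Except in Proposition \ref{p:rigid}, the ground field can be any complete algebraically closed extension of $K$.

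\subsection{The spectral polynomial}
Let $\cH$ be a local system of rank $n$ on a closed annulus $\sA$ with coordinate $z$. Put $\partial=z\,d/dz$ and $\theta=p^{-e/2}$. The \emph{relative radius} of a disc or a point in $\sA$ is its radius divided by $|z|$.

Let $x\in\sA$, and extend scalars so that $x$ lifts to a rational point $z_0$. We call $\cH$ \emph{diagonal at} $x$ if, on the closed disc of relative radius $\theta$ around $z_0$, it has the form $\bigoplus_{i=1}^n\cK(f_i)$ for units $f_i$. The numbers
\[
y_i=(\partial f_i/f_i)(z_0)
\]
are the \emph{eigenvalues} of $\cH$ at $x$. The $f_i$ are unique up to order and $p^e$-th powers. By Cauchy's estimate, the eigenvalues are well defined up to an error of $p^{-e}/\theta=\theta$.

By (A), the diagonal locus is open, and the $y_i$ are \'etale locally given by analytic functions. The coefficients of $\prod(y-y_i)$ are invariant up to $\theta$ under the Galois group of the completed residue field $\kappa(x)$. By Ax's lemma \cite{Ax}, they lie within $C\theta$ of $\kappa(x)$. Hence:
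\begin{equation}\label{eq:local}
\text{the coefficients of $\textstyle\prod(y-y_i)$ are locally within $C\theta$ of analytic functions.}
\end{equation}
The same holds for a local system on $\sA\times B$, where $B$ is a space of parameters.

We call a monic polynomial $P\in\cO(\sA)[y]$, with coefficients bounded by $C$, a \emph{spectral polynomial} of $\cH$ if the following holds. There are finitely many closed discs of relative radius $\theta^{1/2}$, called \emph{holes}, outside which $\cH$ is diagonal and $\prod(y-y_i)=P+o(1)$.

\begin{lem}\label{l:poly}
A local system of level $e$ on $\sA$ has a spectral polynomial. The implied constants do not depend on $\sA$.
\end{lem}

\begin{proof}
Let $x$ have relative radius $\varrho>0$. The image of the wild inertia group of $\kappa(x)$ is a $p$-group. By Sylow's theorem, it is conjugate into $\mu_{p^e}\wr S_n$. Thus, $\cH$ becomes a sum of characters $\cK(f_i)$ after a tame extension of $\kappa(x)$, followed by a bounded number of Kummer extensions of degree $p$. The open disc of relative radius $\varrho$ around $z_0$ maps to $x$. Tame extensions split on it, and a unit on a disc acquires a $p$-th root when the radius is divided by $p^3$. So $\cH=\bigoplus\cK(f_i)$ on the disc of relative radius $c\varrho$, and $\cH$ is trivial on the disc of relative radius $cp^{-e}\varrho$. In particular, $\cH$ is diagonal at every point of relative radius at least $C\theta$.

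Next, every point of $\sA$ either has relative radius at least $1/p$, or lies in a closed disc of relative radius $1/p$. On such a disc, consider the connection given by the structure sheaf of a finite cover trivialising $\cH$. Dwork's transfer theorem \cite[\S9.6]{Kedlaya} says that its radius of convergence is everywhere at least its generic radius at the boundary point. Hence $\cH$ is trivial on \emph{every} disc of relative radius $cp^{-e}$. Cauchy's estimate for the units $f_i^{1/p^e}$ on these discs gives $|y_i|\le C$ on the whole diagonal locus.

The non-diagonal locus is compact, so it is covered by finitely many open discs of relative radius $C\theta$. Let $\sA'$ be their complement. On an affinoid subdomain of $\bP^1$, the sheaf of functions bounded by a given constant has no $H^1$, since Mittag-Leffler decompositions do not increase norms \cite{vdP}. Thus, the functions in \eqref{eq:local} can be chosen globally on $\sA'$. Their principal parts at the deleted discs are bounded by $C$, hence by $C\theta^{1/2}$ outside the concentric discs of relative radius $\theta^{1/2}$. Removing these principal parts gives $P$.
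\end{proof}

Suppose the roots of $P$ fall into well separated clusters. Outside the holes, we can then decompose $\cH$ by grouping the $\cK(f_i)$ according to the cluster near $y_i$.

\begin{lem}\label{l:split}
Fix $\sigma>0$. Let $P$ be a spectral polynomial of $\cH$. Suppose that, on a hole, the roots of $P$ form clusters of diameter at most $\sigma$, at mutual distance at least $p^2\sigma$. For large $e$, the above decomposition extends across this hole.
\end{lem}

\begin{proof}
Let $Y_0$ be the hole, $z_1$ a centre, and $Y$ a slightly larger open disc, with coordinate $w=z/z_1-1$. The roots of $P$ vary by $o(1)$ on $Y$. Choose a number $y_\alpha$ in each cluster, and put $c_\alpha=y_\alpha/\pi p^e$, $\varrho=p^{-e-2}/\sigma$ and $H=\{|h|\le\varrho\}$. On $Y-Y_0$, we have $\cH=\bigoplus\cH_\alpha$. A local summand $\cK(f)$ of $\cH_\alpha$ satisfies $|d\log f/dw-y_\alpha|\le\sigma$. Integrating, we find
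\[
f(w+h)/f(w)=\exp(y_\alpha h+g),\qquad |g|\le p^{-e-2},\qquad h\in H.
\]
By \eqref{eq:LK}, the sheaf $\cH_\alpha\otimes\cL(-c_\alpha w)$ is trivial on $H$-orbits, hence $H$-equivariant.

Extend $\cH|_Y$ by zero to $\bA^1$. By Lemmas \ref{l:vanish} and \ref{l:lisse}, its Fourier transform is locally constant outside the discs $|s+c_\alpha|\le1/\varrho$. It vanishes for $|s|\gg0$ by Lemma \ref{l:vanish}, as $\cH|_Y$ is equivariant under sufficiently small translations. The complement of the discs is connected, so the transform is supported on them. The discs are disjoint, and Fourier inversion gives a decomposition of $\cH|_Y$. Its $\alpha$-th summand is killed by convolution with $\cL(c_\beta h)|_H$ for $\beta\neq\alpha$. Therefore, it restricts to $\cH_\alpha$ on $Y-Y_0$.
\end{proof}

\subsection{Rigidity}\label{ss:rigidity}
Fix $d\geq1$, a sequence of positive numbers $\delta_e\to0$, and finitely many $a\in K$ with $|a|\le p^{-2}$, with multiplicities $n_a$ adding up to $n$. An \emph{$e$-datum} consists of a local system $\cH$ on $\delta_e\le|z|\le1$, local systems $\cH_a$ of rank $n_a$ on $1/p\le|z|\le1/\delta_e$, and an isomorphism
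\begin{equation}\label{eq:datum}
\cH\simeq\bigoplus_a\cK(\exp(az^d))\otimes\cH_a\qquad\text{on }1/p\le|z|\le1,
\end{equation}
all defined over one ring of level $e$. By \eqref{eq:LK}, we can glue $\cH$ to $\bigoplus\cL(az^d/\pi p^e)\otimes\cH_a$. We obtain a local system $\widetilde\cH$ on $\delta_e\le|z|\le1/\delta_e$.

Let $\fA$ be the set of monic polynomials in $y$ of degree $n$, with coefficients polynomial in $z$, which have $n_a$ roots of the form $daz^d+O(1)$ at $z=\infty$ for each $a$. By the theory of Newton polygons, $\fA$ is cut out by affine linear conditions in the finite-dimensional space of polynomials of $z$-degree at most $nd$. It contains
\[
P^0=\prod_a(y-daz^d)^{n_a}.
\]

Every $e$-datum determines, up to $o(1)$, a bounded element $P\in\fA$ which is a spectral polynomial of $\widetilde\cH$ on each fixed annulus. To see this, apply Lemma \ref{l:poly} to $\cH$ and $\cH_a$. The resulting polynomials $P_\cH$ and $P_a$ are bounded on very long annuli. So, on a fixed annulus, the negative powers of $z$ in $P_\cH$ and the positive powers in $P_a$ contribute $o(1)$. By \eqref{eq:datum},
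\[
P_\cH(z,y)=\prod_aP_a(z,y-daz^d)+o(1)\qquad\text{on }|z|=1.
\]
Comparing Laurent expansions, both sides are within $o(1)$ of a polynomial of $z$-degree at most $nd$. This polynomial satisfies the linear conditions defining $\fA$ up to $o(1)$, as required.

\begin{prop}\label{p:rigid}
Let $\eps_0>0$ and let $e$ be sufficiently large. Let $\phi$ be an analytic map from a closed disc over $K$ to the space of polynomials of $z$-degree at most $nd$. Suppose its value at every $K$-point is within $o(1)$ of the polynomial of an $e$-datum. Then the image of $\phi$ has diameter less than $\eps_0$.
\end{prop}

\begin{proof}
Suppose there are counterexamples $\phi_e$ for infinitely many $e$. The images of the Gauss points lie in a compact polydisc. Along an ultrafilter, they converge to a point $P_\infty\in\fA^\an$. From now on, $e\to\infty$ along this ultrafilter.

\emph{Step 1: equisingular deformations.} For $P\in\fA$, let $\Sigma_P$ be the smooth projective model of the reduced curve $P=0$. Call a point of the $z$-line \emph{special} if it is $0$, $\infty$, or a point where the number of distinct roots drops. Let $S_P\subset\Sigma_P$ be the preimage of the special points. The Zariski closure of $P_\infty$ has a smooth dense open subset $Y$ over which the $\Sigma_P$ form a smooth family, the special points and $S_P$ are finite \'etale, and the multiplicities of the components are constant. Let $Y_0$ be a compact neighbourhood of $P_\infty$ in $Y^\an$. Constants may now depend on $Y_0$.

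By compactness, we can choose discs $\sD'\subsetneq\sD$ centred at each special point, with $\sD'$ open, $\sD$ closed, and radii independent of $P\in Y_0(K)$, as follows. The $\sD$ are disjoint, and each component of $z^{-1}(\sD)$ is a disc with a coordinate $\xi$ in which the projection is a power of $\xi$. Outside the $\sD'$, distinct roots of $P$ differ by at least $c$. Let $\Sigma_P^\circ$ be the part of $\Sigma_P$ lying outside the $\sD'$.

Let $P,P'\in Y_0(K)$ be at distance at most $\eps$, with $\eps$ small. On $\Sigma_P^\circ$, there is a unique root $y'$ of $P'$ near the tautological root $y$, and it has the same multiplicity. By Taylor's formula,
\begin{equation}\label{eq:Taylor}
(y'-y)\frac{dz}{z}=\eta+O(\eps^2)\quad\text{on }\Sigma_P^\circ,\qquad \eta=(\partial_vy)\frac{dz}z,
\end{equation}
where $v$ is a tangent vector to $Y$ and the derivative is taken at fixed $z$. The form $\eta$ has at most simple poles, all in $S_P$. Indeed, above $0$ and $\infty$ the function $y$, respectively $y-daz^d$, is regular throughout the family, so $\partial_vy$ is regular. Above another special point $z_0$, we have $z=z_0+\xi^j$, and
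$z\eta=(\partial_v|_\xi\, y)\,dz-(\partial_vz_0)\,dy$
is regular.

\emph{Step 2: many nearby data.} Fix a small $\eps<\eps_0$ in $|K^\times|$. For any neighbourhood of $P_\infty$ and $e$ large, $\phi_e$ maps all but finitely many residue discs into that neighbourhood. On each residue disc, $\phi_e$ still has diameter at least $\eps_0$. Pass to a closed subdisc on which the diameter is exactly $\eps$. After translation and rescaling, $\phi_e$ has non-constant reduction there. As $k$ is infinite, it takes infinitely many values at mutual distance $\eps$. Moreover, the $K$-points of a small neighbourhood of $P_\infty$ are as close as we like to $Y_0(K)$, because $Y$ is smooth. We obtain
\[
P_0,P_1,P_2,\ldots\in Y_0(K),\qquad |P_i-P_j|=\eps\quad(i\ne j),
\]
such that $P_i$ is within $o(1)$ of the polynomial of an $e$-datum $\widetilde\cH_i$. Write $\Sigma$, $\Sigma^\circ$, $S$ for the objects attached to $P_0$, and $y_i$ for the root of $P_i$ on $\Sigma^\circ$ from Step 1.

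\emph{Step 3: cyclic covers.} By Lemma \ref{l:split}, the pull-back of $\widetilde\cH_i$ to $\Sigma^\circ$ has a summand with eigenvalues $y_i+o(1)$. Its rank $n'$ is the multiplicity of $y_i$. Outside the $\sD'$, the sheaves $\widetilde\cH_i$ have level $e+b$, for a constant $b$. So the $p$-primary part of the determinant of this summand is a $\mu_{p^{e+b}}$-torsor $\chi_i$ on $\Sigma^\circ$. On an annulus above $\sD-\sD'$, the torsor $\chi_i/\chi_0$ is given by a unit $g_i$. By the definition of eigenvalues,
\begin{equation}\label{eq:dlog}
d\log g_i=p^bn'(y_i-y_0)\frac{dz}z+o(1)
\end{equation}
at the two boundary points of the annulus, hence on all of it.

Factor $g_i=\xi^jg_i^+g_i^-$, where $g_i^+$ is a unit on the whole disc, and $g_i^-$ is a unit on the exterior of the inner disc with $g_i^-(\infty)=1$. Then $\xi\,d\log g_i^-/d\xi$ is the negative part of the Laurent series $\xi\,d\log g_i/d\xi$. Since $\eta$ has at most a simple pole, \eqref{eq:Taylor} and \eqref{eq:dlog} show that this negative part is $O(\eps^2)$. Integrating, $g_i^-=1+O(\eps^2)$ on the outer half of the annulus. So $g_i^-$ is a $p^N$-th power there, for an integer $N$ independent of $i$ and $e$ with $p^{-N}\le C\eps^2$. Replacing $g_i$ by $\xi^jg_i^+$, we extend the $\mu_{p^N}$-torsor induced by $\chi_i/\chi_0$ from the outside of these discs to $\Sigma-S$.

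By (B), there are only finitely many $\mu_{p^N}$-torsors on $\Sigma-S$. Two indices $i\ne j$ therefore give the same torsor, and $g_i/g_j$ is a $p^N$-th power on every outer half-annulus. By \eqref{eq:dlog}, we get $|y_i-y_j|\le C\eps^2$ on all sheets above the boundary circle of the disc $\sD$ at $0$. As the degrees are bounded, this gives $\eps=|P_i-P_j|\le C\eps^2$. The constant depends only on $Y_0$ and the fixed data, so this is absurd for small $\eps$.
\end{proof}

\section{Isomonodromic deformations}\label{s:iso}

\subsection{Families}
Let $\Delta=\{0<|\lambda|\le1\}$, and let $B\to\Delta$ be a connected finite \'etale cover on which $\lambda$ has an $r!$-th root. Let $Q_{>d}\subset Q$ be spanned by the $u^{-j}$ with $j>d$. For $0\le d<r$ and $R\gg0$, consider at each $x\in D$ the region
\[
V_d(R)=\{(u,b):u\neq0,\ |\lambda u^{-d-1}|\geq R\}.
\]
A \emph{family} over $B$ is a local system $\cF$ on $U^\an\times B$ admitting, for some $R$, compatible decompositions
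\[
\cF|_{V_d(R)}=\bigoplus_{q\in Q_{>d}}\cL(\lambda q)\otimes\cF^d_q
\]
with the following properties. The $\cF^0_q$ are finite; for $d>0$ and all $R'$, the $\cF^d_q$ are finite outside $V_{d-1}(R')$; and $\cF$ is finite outside the regions $V_{r-1}(R')$. Families are stable under tensor products and duals, and their fibres are meromorphic.

\begin{prop}\label{p:flow}
\begin{enumerate}
\item Let $\lambda_0\in\Delta(K)$. Every meromorphic local system is the fibre of a family over some $B$, at a point $b_0$ above $\lambda_0$.
\item If $\cF$ and $\cF'$ are families over $B$, the modules $\Hom(\cF_b,\cF'_b)$ form a locally constant sheaf on $B$ with finite monodromy.
\end{enumerate}
\end{prop}

\begin{proof}
For (2), apply Lemma \ref{l:lisse} and the remarks following it to $\cF^\vee\otimes\cF'$, over compact parts of $B$. The monodromy is finite because the sheaf embeds in the restriction of $\cF^\vee\otimes\cF'$ to a constant section of $U^\an\times B$.

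For (1), write the given local system as $\bigoplus\cL(\lambda_0q)\otimes N_q$ near each $x$. All constructions on the $u$-discs below are $\mu_m$-equivariant, and so descend to $X$.

\emph{Step 1: unfolding.} Let $\exp_e$ be a truncation of the exponential series such that $|\exp_e(w)/\exp(w)-1|\le p^{-e-2}$ for $|w|\le p^{-2}$. Its zeros satisfy $|\pi|\le|w|\le1$. For $q=\sum a_ju^{-j}$, put
\[
f_q=\prod_j\exp_e(\gamma a_jz_j^j),\qquad z_j=(p^e\pi\lambda/\gamma)^{1/j}u^{-1}.
\]
Here $\gamma\in K^\times$ is fixed so that $|\gamma a_j|\le p^{-2}$ for all coefficients that occur. By \eqref{eq:LK},
\begin{equation}\label{eq:fold}
\cK(\exp_e(\gamma a_jz_j^j))=\cL(\lambda a_ju^{-j})\qquad\text{on }|z_j|\le1.
\end{equation}
We call the zeros of the $j$-th factors \emph{branch points of order $j$}. They satisfy $1<|z_j|\le C$. Moreover, $|z_j/z_{j+1}|\le Cp^{-e/r^2}$ for all $\lambda\in\Delta$. So, for large $e$, the branch points form disjoint sections close to $x$. Put $\delta_e=p^{-e/2r^2}$.

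Inside a fixed small circle around each $x$, replace the given local system by $\bigoplus\cK(f_q)\otimes N_q$, with $\lambda=\lambda_0$. For large $e$, the result has level $e$, and it is algebraic by (B). A finite cover of a punctured curve in characteristic zero extends over a finite \'etale cover of the configuration space of the punctures. Pulling back, we obtain $B$, $b_0$, and a local system $\cH$ of level $e$ on the complement of the branch points in $U^\an\times B$.

\emph{Step 2: the splitting persists.} We claim that for large $e$ and $d=r,\dots,1$, the decomposition at $b_0$ extends over all of $B$ to a decomposition
\begin{equation}\label{eq:persist}
\cH=\bigoplus_{q\in Q_{>d-1}}\cK(f_q)\otimes\cH_q^{d-1}\qquad\text{on }|z_d|\geq1/p,
\end{equation}
where $\cH^{d-1}_q$ has level $e$ and is unramified at the branch points of order at least $d$. We use descending induction, starting from $\cH_0^r=\cH$. Fix $q\in Q_{>d}$ and write $z=z_d$. Then $\cG=\cH_q^d$ is a local system of level $e$ on $\{\delta_e\le|z|\le1\}\times B$. We use the notation of \S\ref{ss:rigidity} for the numbers $a=\gamma a_d$ occurring in $\cG_{b_0}$.

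Let $s(b)$ be the distance, at the Gauss point of $|z|=1$, between $P^0$ and the polynomial $\prod(y-y_i)$ formed from the eigenvalues of $\cG_b$. By \eqref{eq:local}, the function $\max(s,C\theta)$ is continuous on $B$. The formula for $f_q$ gives $s(b_0)=o(1)$. Choose $s_0>0$, independent of $e$, so small that when $s(b)<s_0$, the roots of the spectral polynomial on $1/p\le|z|\le1$ cluster around the $daz^d$ as in Lemma \ref{l:split}. This is possible because negative powers of $z$ contribute $o(1)$. Let $B'$ be the connected component of $b_0$ in $\{s<s_0\}$. By Lemma \ref{l:split} and (A), $\cG$ decomposes accordingly on $\{1/p\le|z|\le1\}\times B'$.

This decomposition extends to the disc $\{|z|\geq1\}\times B'$. Indeed, $\cG$ is trivialised there by a finite flat cover, branched along disjoint sections. Over $|z|=1$, the projectors are locally constant functions on the cover, so they are given by idempotents in its structure sheaf. Locally on $B'$, embed this sheaf as a direct summand of a free module. An idempotent extends to the disc exactly when the Laurent coefficients of its coordinates at positive powers of $z$ vanish. These coefficients are analytic on the base. They vanish near $b_0$ by (A), hence on all of $B'$.

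The local monodromy along a section is constant. So, after untwisting by $\cK(\exp_e(az^d))$, the summands are unramified at the branch points of order $d$, as they are at $b_0$. Thus, \eqref{eq:persist} holds for $\cG$ over $B'$, and every point of $B'$ gives an $e$-datum.

It remains to show that $B'=B$. Fix $s_1\in(0,s_0)$ outside $|K^\times|$, and suppose $s(b)=s_1$ for some $b\in B'$. Apply \eqref{eq:local} at the Gauss point above $b$. A neighbourhood of this point contains the product of a circle of radius close to $1$ with a neighbourhood of $b$. Taking Laurent coefficients, we see that near $b$ the polynomial $P$ of the $e$-datum is within $o(1)$ of an analytic map $\phi$. Some coefficient of $\phi-P^0$ has absolute value $s_1$ at $b$. Since $s_1\notin|K^\times|$, the point $b$ lies in an annulus on which this coefficient is a unit of non-zero degree. It therefore varies by more than $s_1/2$ on some closed disc in the annulus. This contradicts Proposition \ref{p:rigid}. Hence $s<s_1$ on $B'$, so $B'$ is closed as well as open. This proves the claim.

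\emph{Step 3: folding back.} Take $\cH$ outside the discs $|z_r|>1$. For $0\le d<r$, take
\[
\bigoplus_{q\in Q_{>d}}\cL(\lambda q)\otimes\cH_q^d\qquad\text{on }|z_{d+1}|\geq1/p,\ \ |z_d|\le1,
\]
omitting the last condition when $d=0$. These glue by \eqref{eq:fold} and \eqref{eq:persist}. The result is a family with the required fibre at $b_0$.
\end{proof}

\subsection{Degeneration}
Call a local system on $\Gm^\an$, with coordinate $v$, \emph{pure of order $d$} if it is Kummer near $\infty$ and of the form $\bigoplus_a\cL(av^{-d})\otimes N_a$ near $0$, with $N_a$ Kummer. A \emph{chain} consists of an algebraic local system $\cG$ on $U$ and the following $\mu_m$-equivariant data at each $x\in D$:
\begin{itemize}
\item pure local systems $\cG_q^d$ of order $d$, for $1\le d\le r$ and $q\in Q_{>d}$, almost all zero;
\item an isomorphism between the Kummer local systems given by $\cG$ at $x$ (on the $u$-disc) and by $\cG_0^r$ at $\infty$;
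\item for $d>1$, isomorphisms between the component $N_a$ of $\cG^d_q$ at $0$ and the Kummer local system given by $\cG^{d-1}_{q+au^{-d}}$ at $\infty$.
\end{itemize}
Chains form a tensor category, in which the indices $q$ add. The \emph{formal type} of a chain consists of the components at $0$ of the $\cG_q^1$.

\begin{prop}\label{p:chain}
There is an exact, fully faithful tensor functor from meromorphic local systems to chains. Its image is closed under subobjects, and it preserves formal types, compatibly with tensor products.
\end{prop}

\begin{proof}
Let $\cF$ be a family over $B$. By (B), an end of $B$ above $\lambda=0$ is a punctured disc whose coordinate $\lambda'$ is a root of $\lambda$. Over the full disc, consider the degeneration of $X$ whose special fibre carries, at each $x$, a string of lines with coordinates $v_d=u/\lambda^{1/d}$, $d=r,\dots,1$. Near the component $X$ and its nodes, $\cF$ is finite. Near the $d$-th line with the point $v_d=0$ removed, the $\cF_q^d$ are finite, where $\cF^r_0=\cF$.

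By (B), after extracting a root of $\lambda'$, these sheaves extend over any given compact part of the smooth locus of the special fibre, away from the punctures. Their restrictions define $\cG$ and the $\cG^d_q$. Near the node $v_d=0$, we have $\cF^d_q=\bigoplus_a\cL(av_d^{-d})\otimes\cF^{d-1}_{q+au^{-d}}$. The second factors are finite, so by (B) they are trivialised by roots of the coordinates. The same holds near the puncture $v_1=0$. This shows that $\cG^d_q$ is pure, and provides the isomorphisms at the nodes. We have thus attached a chain to $\cF$ and an end of $B$.

By (A), for $|\lambda'|$ small, the extended sheaves are constant in $\lambda'$ on the compact parts. So the family is recovered near the end by gluing the pieces of the chain along the Kummer regions. In particular, morphisms and subobjects of chains are the same as morphisms and subobjects of the families near the end.

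Now fix a path in the profinite fundamental groupoid of $\Delta$ from $1$ to the tangential base point at $0$. It assigns an end of $B$, with compatible roots of $\lambda$, to each point $b_0$ above $1$. Given a meromorphic local system, choose $(B,b_0,\cF)$ by Proposition \ref{p:flow}(1) and take the chain at this end. By Proposition \ref{p:flow}(2), morphisms at $b_0$ correspond bijectively, along the path, to morphisms near the end. Hence the construction is independent of the family and fully faithful. It is exact because $B$ is connected. It is a tensor functor because tensor products of families are families. The formal types of the fibres form a finite local system over $B$, so the path identifies those at $b_0$ with those of the chain.

Finally, a subchain gives a subobject of $\cF_b$, for a $K$-point $b$ near the end. This subobject is meromorphic, so it extends to a family by Proposition \ref{p:flow}(1). By (2), its inclusion extends over a finite \'etale cover of $B$. Lifting our path backwards to this cover, we obtain the required subobject of $\cF_{b_0}$.
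\end{proof}

\section{Passage to connections}\label{s:RH}

\subsection{Pure local systems}
Call a connection on $\mathbb G_{m,\bC}$ \emph{pure of order $d$} if it is regular at $\infty$ and its exponents at $0$ lie in $\bC v^{-d}$.

\begin{prop}\label{p:pure}
There is an exact, fully faithful tensor functor $\Phi$ from pure $\ell$-adic local systems of order $d$ to pure connections of order $d$, whose image is closed under subobjects. It commutes with $\mu_m$. It preserves formal types at $0$ and $\infty$, by $\mu_m$-equivariant isomorphisms of tensor functors.
\end{prop}

We shall use the comparison between algebraic and analytic \'etale cohomology \cite{Berkovich, Berkovich2}: analytification of constructible complexes is fully faithful and commutes with the six operations. Via $K\simeq\bC\simeq\sE$ and the Riemann--Hilbert correspondence, we also regard algebraic $\ell$-adic complexes as regular holonomic complexes. We normalise the operations on holonomic modules as for sheaves, and write $\FT_{\mathrm{dR}}$ for their Fourier transform. It takes a regular module with singular points $a$ to a module which is regular at $0$, smooth on $\Gm$, and has exponents $az$ at $\infty$ \cite[Chapter XII]{Malgrange}.

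\begin{proof}
We first take $d=1$. Put $z=1/v$, let $j:\Gm\to\bA^1$ be the inclusion into the $z$-line, and set
\[
\cP(\cF)=\FT^{-1}(j_!\cF).
\]
This functor is fully faithful and takes tensor products to convolutions.

\emph{Step 1: $\cP(\cF)$ is an algebraic perverse sheaf.} We work over $\Lambda$, with $s$ the dual coordinate. By Lemma \ref{l:lisse}, $\cP(\cF)$ is locally constant away from the points $s=a$, where $az$ runs over the exponents of $\cF$. By (B), algebraicity follows once we show that its cohomology sheaves are constructible, with finite monodromy, near these points and $\infty$.

Let $N$ be the Kummer local system agreeing with $\cF$ near $z=0$. Outside a small disc around $0$, both are equivariant under small translations. By Lemma \ref{l:vanish}, we get $\cP(\cF)=\cP(N)$ for $|s|\gg0$. The substitution $z\mapsto z/s$ shows that $\cP(N)$ is trivialised by a root of $s$. To treat $s=a$, twist so that $a=0$, and cut the $z$-line at a large radius $R$. For $|s|<1/R$, the part $|z|\le R$ contributes a constant complex. On $|z|>R$, the summands with non-zero exponent contribute nothing, by Lemma \ref{l:vanish}. The summand $N_0$ contributes $\cP(N_0)$, since $j_!N_0$ is acyclic on $|z|\le R$. Thus, near $s=0$, the complex $\cP(\cF)$ is an extension of a constant complex by $\cP(N_0)$. The constant complex is perfect, as one sees at $s\neq0$. This proves algebraicity.

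The stalks of $\cP(\cF)$ are the groups $H^1_c$ and $H^2_c$ of $\cF\otimes\cL(-sz)$, in degrees $-1$ and $0$. The latter vanishes unless $s$ is one of the $a$. The sheaf in degree $-1$ has no punctual sections, because $\Hom(\cL(az)[1],j_!\cF)=0$. So $\cP(\cF)$ is perverse. Conversely, the transform of an algebraic perverse sheaf is locally constant on $\Gm$ by Lemma \ref{l:lisse}. It lies in degree $0$ there, as the relevant $H^0_c$ and $H^2_c$ vanish.

We pass to $\ell$-adic coefficients and define $\Phi(\cF)=\FT_{\mathrm{dR}}\cP(\cF)|_{\Gm}$. Since $R\Gamma_c(\cP(\cF))=0$, we have $\FT_{\mathrm{dR}}\cP(\cF)=j_!\Phi(\cF)$. Hence $\Phi$ is an exact, fully faithful tensor functor. Subobjects of $\cF$ and of $\Phi(\cF)$ both correspond to perverse subsheaves of $\cP(\cF)$ with $R\Gamma_c=0$.

\emph{Step 2: local sections.} Let $x\in\{0,\infty\}$. Write $H_x(\cF)$ for the space of germs of sections on a punctured disc at $x$. For a connection $M$, let $H_x(M)$ be the space of formal horizontal sections. We construct a natural isomorphism
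\begin{equation}\label{eq:theta}
H_x(\cF)\simeq H_x(\Phi\cF),
\end{equation}
compatible with products, units and $\mu_m$. Consider the maps
\[
\bA^1\xleftarrow{\ \mu\ }\Gm\times\bA^1\xrightarrow{\ \jmath\ }\bP^1\times\bA^1\xleftarrow{\ i\ }\{x\}\times\bA^1,\qquad\mu(z,s)=s/z,
\]
and put $\Theta=i^*\jmath_*\mu^*$. Pull-backs are monoidal for convolution along $\bA^1$. By adjunction, $\jmath_*$ and hence $\Theta$ are lax monoidal. Analytification and the Riemann--Hilbert correspondence preserve this structure. Each of the two Fourier transforms is a monoidal equivalence commuting with pull-back in the base. So it also commutes with $\jmath_*$ as a lax monoidal functor.

Let $M$ be the restriction to $\Gm$ of either transform of $\cP=\cP(\cF)$. The transform of $\mu^*\cP$ is $M(zw)$ on $w\neq0$. After the change of variable $z\mapsto zw$, the transform of $\Theta\cP$ on $w\neq0$ becomes the constant complex with fibre $i^*\jmath_*M$. The degree zero cohomology of this fibre is $H_x(M)$, compatibly with products. This is clear for sheaves. For connections, $i^*\jmath_*$ and its products depend only on the formal completion, and $i^*\jmath_*$ vanishes on the purely irregular part; so the claim follows from the regular case. Writing $\mathbf 1$ for $\cP$ of the constant sheaf, we conclude that both sides of \eqref{eq:theta} equal $\Hom(\mathbf 1,\Theta\cP)$.

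\emph{Step 3: formal types.} If $N$ is Kummer, then $\cP(N)$ is smooth away from $0$, so $\Phi(N)$ is regular. A path in $\bC^\times$ from $1$ to $\zeta$ gives an isomorphism $N\simeq\zeta^*N$. It is the parallel transport of the identity in the locally constant sheaf $z\mapsto\Hom(N,z^*N)$. The two Fourier transforms, taken relative to $z$, identify this sheaf and its analogue for $\Phi(N)$ with $z\mapsto\Hom(\cP(N),(z^{-1})^*\cP(N))$. Thus, $\Phi$ respects the isomorphisms given by paths.

The Tannakian group of Kummer local systems is the product of $\mathbb G_a$ and a diagonalisable group. As $\sE$ is algebraically closed, the fibre functors $N\mapsto N_1$ and $N\mapsto\Phi(N)_1$ are tensor isomorphic. By naturality, such an isomorphism commutes with the isomorphisms given by paths. So it is a $\mu_m$-equivariant tensor isomorphism $\Phi(N)\simeq N$. Twisting by $\cL(az)$ translates $\cP$ by $a$, and therefore
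\[
\Phi\Big(\bigoplus\cL(az)\otimes N_a\Big)\simeq\bigoplus\cE^{az}\otimes N_a.
\]
Now let $\cF'$ be the local system of this form given by the formal type of $\cF$ at $x$. The identification of their germs is an element of $H_x(\cF^\vee\otimes\cF')$. By \eqref{eq:theta}, it gives a formal isomorphism between $\Phi\cF$ and $\Phi\cF'$. This isomorphism is natural, equivariant and compatible with tensor products.

\emph{Step 4: arbitrary order.} Let $[d]$ be the $d$-th power map of $\Gm$. On both sides, $[d]_*$ identifies pure objects of order $d$ with pure objects of order $1$ that are modules over the algebra $[d]_*1$. It takes tensor products to tensor products over this algebra, and it preserves $H_x$. Step 3 identifies the two algebras, equivariantly. The proposition follows.
\end{proof}

\subsection{Proof of Theorem \ref{t:RH}}
Apply Proposition \ref{p:chain} over each $\cO/\ell^i$ and pass to the limit. Subobjects are still matched after inverting $\ell$, as one sees by intersecting with lattices. Then apply Proposition \ref{p:pure} to the pure pieces. We obtain an exact, fully faithful tensor functor to \emph{complex chains}, which consist of a topological local system on $U(\bC)$ and pure connections, with the same kind of gluing isomorphisms. Its image is closed under subobjects, and it preserves formal types.

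It remains to recall that complex chains are equivalent to connections with exponents in $Q$. By the theorem of Deligne and Malgrange, such a connection amounts to a local system on $U(\bC)$ with a $\mu_m$-equivariant Stokes filtration, indexed by $Q$, on the circle of $u$-directions at each $x$. This is an equivalence of tensor categories, and the associated graded is the formal type \cite{Malgrange, Sabbah}. By the level structure of Stokes filtrations \cite[Chapter 3]{Sabbah}, a filtration indexed by polynomials of degree at most $d$ is equivalent to one indexed by their leading terms $au^{-d}$, together with a filtration on each graded piece indexed by polynomials of degree less than $d$. Finally, a local system on the circle with a filtration indexed by $\bC u^{-d}$ is the same as a pure connection of order $d$. Descending induction on $d$ gives the equivalence. \qed

\section{Local systems in characteristic $p$}\label{s:charp}

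We return to a pair $(X,D)$ over $\cO_K$, and choose the coordinates $t$ along the sections in $D$. We regard $G$ as a group over $\Ql\subset\sE\simeq\bC$.

\subsection{Reduction of formal types}\label{ss:types}
Say that $q\in u^{-1}K[u^{-1}]$ has \emph{good reduction} if the restriction of $\cL(q)$ to $|u|=1$ is the pull-back of a local system $\bar\cL(q)$ on $\mathbb G_{m,k}$. If $q$ has coefficients in $\cO_K$, this holds and $\bar\cL(q)$ is the Artin--Schreier sheaf of $\bar q$. The theory of $\pi$-exponentials \cite{Matsuda, Pulita} shows that every character of $\mathrm{Gal}(k(\!(u)\!))$ of $p$-power order is of the form $\bar\cL(q)$.

A formal $G$-connection $\tau$ is described by a torus $S\subset G$, an element $A\in X_*(S)\otimes Q$, and a formal monodromy $h\in N_G(S)$. These satisfy $h^m\in Z_G(S)$ and $h(A)(u)=A(\zeta u)$, where $\zeta$ is a fixed generator of $\mu_m$. On a representation $V=\bigoplus V_\chi$, graded by the characters of $S$, it gives $\bigoplus\cE^{\chi(A)}\otimes N_\chi$. Here $N_\chi$ has monodromy $h^m|V_\chi$, and $h$ provides the descent datum. Replacing $\cE$ by $\cL$ gives a $G$-local system $\tau_K$ on $\Gm^\an$.

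Suppose that $p\nmid m$, that $h$ lies in a compact subgroup of $G(\Ql)$ of order prime to $p$, and that all $\chi(A)$ have good reduction. Replacing $\cE$ by $\bar\cL$, we then obtain a $G$-local system on $\mathbb G_{m,k}$. Let $\bar\tau$ be its local monodromy at $0$, and let $\Pi\subset S$ be the image of wild inertia. We say that $\tau$ has \emph{good reduction} if, in addition, $Z_G(\Pi)^\circ=Z_G(S)$.

\begin{lem}\label{l:lift}
If $p\nmid|W|$, every continuous homomorphism $\mathrm{Gal}(k(\!(t)\!))\to G(\Ql)$ is conjugate to $\bar\tau$ for some $\tau$ with good reduction.
\end{lem}

\begin{proof}
The image $\Pi$ of wild inertia is a finite $p$-group. It normalises a maximal torus, and so lies in it. The prime $p$ is good and does not divide the index of connection. Hence $L=Z_G(\Pi)^\circ$ is a Levi subgroup, and $\Pi$ lies in $S=Z(L)^\circ$. The Galois group normalises $L$ and acts on $S$ through a subquotient of $W$, hence through $\mu_m$ with $p\nmid m$. Let $h$ be the image of a generator of a complement to wild inertia.

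Over $k(\!(u)\!)$, the homomorphism is the product of a tame one and an $S$-valued character of $p$-power order. The latter is a $\mu_m$-equivariant map from $X^*(S)\otimes\bZ_p$ to the group of characters of $p$-power order. Its source is projective over the group ring $\bZ_p[\mu_m]$. So it lifts equivariantly to the $\bZ_p$-module of polynomials with good reduction. This lift is the required $A$.
\end{proof}

\subsection{Proof of Theorem \ref{t:main}}
The last assertion is Lemma \ref{l:lift}. Let $\rho$ be a $G$-local system on $U_k$, and choose isomorphisms between its local monodromies and the $\bar\tau_x$. These place tori $S_x$ in $G$.

The compact image of $\rho$ fixes a point in the extended building of $G$ over a finite extension of $\breve{\mathbb Q}_\ell$. Since $\Pi_x$ has order prime to $\ell$, its fixed locus is the building of $Z_G(\Pi_x)^\circ$ \cite{PY}. The bounded central subgroup $S_x[p^\infty]$ of this group acts trivially on its building. Thus, the image of $\rho$ and all the groups $S_x[p^\infty]$ fix a common point. They therefore preserve a common $\cO$-lattice in each representation $V$ of $G$. We reduce this lattice modulo $\ell^i$.

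Pull back $\rho_V$ to the affinoid $U^\circ\subset U_K^\an$ of points with reduction in $U_k$. By (A), it extends to a neighbourhood of $U^\circ$. The chosen isomorphism at $x$ is defined on a punctured \'etale neighbourhood of $x$ in $X_k$. This neighbourhood lifts to the formal completion of $X$. On the generic fibre of its punctured part, we obtain an isomorphism between $\rho_V$ and $(\tau_{x,K})_V$. By (A), it extends to an annulus $1-\eps<|t|<1$ in the residue disc of $x$. We use it to glue $\rho_V$ to $(\tau_{x,K})_V$ on the punctured residue disc.

The construction is compatible with changing $i$, with morphisms of representations and with tensor products. We get an exact tensor functor $\cF_\rho$ from representations of $G$ to meromorphic $\ell$-adic local systems, with formal types $\tau_x$. Its composite with the functor of Theorem \ref{t:RH} is the $G$-connection $\nabla_\rho$.

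The restriction of $\cF_\rho$ to $U^\circ$ is the pull-back of $\rho$, and connected covers of $U_k$ remain connected over $U^\circ$. If $\nabla_\rho\simeq\nabla_{\rho'}$, then $\cF_\rho\simeq\cF_{\rho'}$ by full faithfulness, and so $\rho\simeq\rho'$. For the same reason, the Tannakian group of $\cF_\rho$ contains the monodromy group of $\rho$. This Tannakian group is the differential Galois group of $\nabla_\rho$, since the functor of Theorem \ref{t:RH} is fully faithful and its image is closed under subobjects. \qed

\subsection{Isoclinic local systems}\label{ss:isoclinic}
Let $T$ be a maximal torus and let $\nu=d/m$ be in lowest terms, with $p\nmid dm$. Consider a formal type $\tau$ with $S=T$ and
\[
A=A_du^{-d}+\cdots+A_1u^{-1},\qquad A_j\in X_*(T)\otimes\cO_K,
\]
where $\alpha(A_d)$ is a unit for every root $\alpha$, and $h$ lies in a compact group of order prime to $p$. Every root is then non-trivial on $\Pi$, so $\tau$ has good reduction. We call a $G$-local system on $\mathbb G_{m,k}$ \emph{isoclinic of slope $\nu$ and monodromy $\cC$} if its local monodromy at $0$ is such a $\bar\tau$, and it is tame at $\infty$ with monodromy in the conjugacy class $\cC$.

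\begin{proof}[Proof of Corollary \ref{c:DS}]
Part (1) follows from Theorem \ref{t:main}, because a parabolic subgroup containing the differential Galois group of $\nabla_\rho$ contains a conjugate of the image of $\rho$.

In (2), the connection $\nabla_\rho$ is isoclinic of slope $\nu$ with monodromy $\cC$. By \cite[Theorem 1]{KW}, which for classical groups is due to \cite{JY}, such a connection exists if and only if $\cC\geq\cC_\nu$. For the rigid elliptic pairs of exceptional type, it is unique once its irregular class is fixed \cite[\S3.4]{KW}. Now apply (1).
\end{proof}

More generally, combining Theorem \ref{t:main} with the Riemann--Hilbert correspondence of \cite{HJ}, we see that the isoclinic $\ell$-adic local systems with local data $(\bar\tau,\cC)$ inject into the set of complex points of the braid stack $\mathcal M(\beta_A,\cC)$ studied in \cite{KW}.

\end{document}
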